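\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[left=3cm,marginratio=1:1]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
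\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wh}{\widehat}
\newcommand{\step}[1]{\medskip\noindent\textsl{#1}}

\begin{document}

\title[Topological symmetries of affine systems]{Topological symmetries of affine systems and the H\"older threshold $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an affine diffeomorphism of a homogeneous space $G/B$ of finite volume, compact or not, and let $\cZ^r(f)$ be its $C^r$ centralizer. For every $r\in\{0,1,2,\dots,\infty,\omega\}$ we prove that
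\[
f\text{ is ergodic}\Longleftrightarrow \cZ^r(f)\text{ is a finite-dimensional Lie group}.
\]
The case where $G/B$ is compact and $r=\infty$ is due to Damjanovi\'c, Wilkinson, Wu and Xu.

We also determine the regularity at which rigidity begins. A conjugacy between ergodic affine maps is real analytic as soon as it is H\"older with exponent greater than $1/2$, and this fails for the exponent $1/2$. Continuity alone suffices unless a Levi factor $\so(n,1)$ acts on the radical with half-integral weights. In particular, it suffices when $G$ is solvable or semisimple.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The question behind this paper is: {\em How much smoothness must be imposed on the symmetries of an affine system before they become rigid?}

For a diffeomorphism $f$ of a real analytic manifold and $r\in\{0,1,2,\dots,\infty,\omega\}$, let
\[
\cZ^r(f):=\{h\in\mathrm{Diff}^r:h\circ f=f\circ h\}.
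\]
Here $\mathrm{Diff}^0$ is the group of homeomorphisms and $\mathrm{Diff}^\omega$ is the group of real analytic diffeomorphisms. We give $\cZ^r(f)$ the topology of $C^r$ convergence on compact sets, and we use the $C^\infty$ topology when $r=\omega$.

Damjanovi\'c, Wilkinson, Wu and Xu \cite{DWWX26} recently proved that an affine diffeomorphism $f$ of a \emph{compact} homogeneous space is ergodic if and only if $\cZ^\infty(f)$ is a Lie group. The forward implication comes from their earlier work \cite[Theorem B]{DWWX25}. There it is shown that a bi-Lipschitz symmetry of an ergodic affine map is smooth, and it is remarked that square-integrable derivatives would be enough. Zhang \cite{Zhang} applied the same method to invariant complex structures. These arguments study the derivative of the symmetry, so they do not reach $\cZ^0(f)$.

Continuous symmetries have been understood in special cases. Adler--Palais \cite{AP} and Walters \cite{Wa70} showed that they are affine for ergodic automorphisms of tori and for weakly mixing affine maps of nilmanifolds, respectively. Walters \cite{Wa68} also found ergodic affine maps of tori with non-affine smooth symmetries. Benardete \cite{Ben} and Witte \cite{Wit90} classified homogeneous flows and foliations up to topological equivalence for certain solvable and semisimple groups. In zero entropy there are measurable rigidity theorems of Ratner \cite{Rat} and Witte \cite{Wit87}. We treat all ergodic affine maps on all homogeneous spaces of finite volume.

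\subsection{Main result on ergodicity and Lie centralizers}

Let $G$ be a connected Lie group and $B$ a closed subgroup such that $X=G/B$ carries a $G$-invariant probability measure $\mu$. We call $X$ a \textsl{finite-volume homogeneous space}. The subgroup $B$ need be neither discrete nor cocompact. A map $f\colon X\to X$ is \textsl{affine} if $f(gB)=a\Phi(g)B$ for some $a\in G$ and some $\Phi\in\Aut(G)$ with $\Phi(B)=B$. Ergodicity always refers to $\mu$.

\begin{maintheorem}\label{T:A}
Let $f$ be an affine diffeomorphism of a finite-volume homogeneous space $X$. For every $r\in\{0,1,2,\dots,\infty,\omega\}$,
\[
f\text{ is ergodic}\Longleftrightarrow\cZ^r(f)\text{ is a finite-dimensional Lie group}.
\]
More precisely:
\begin{itemize}
\item If $f$ is ergodic, there is a Lie group of dimension at most $\dim X$, acting analytically on $X$, which is an open subgroup of $\cZ^r(f)$ for every $r$.
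\item If $f$ is not ergodic, then $\cZ^\omega(f)$ contains embedded balls of every dimension, and there is a continuous injective homomorphism $(C_c^\infty((0,1),\RR),+)\to\cZ^\infty(f)$.
\end{itemize}
\end{maintheorem}

\subsection{Main results on the regularity of conjugacies}

Theorem \ref{T:A} leaves open whether the components of $\cZ^0(f)$ away from the identity consist of smooth maps. The answer depends on $G$.

Recall that $\so(n,1)$, $n\ge2$, has a single positive restricted root $\chi$. We call a Lie algebra $\fg$ \textsl{spinorial} if a Levi subalgebra of $\fg$ has an ideal isomorphic to some $\so(n,1)$ whose adjoint action on $\fg$ has $\chi/2$ as a restricted weight. The basic example is $\RR^2\rtimes\mathfrak{sl}_2(\RR)$. Solvable and semisimple Lie algebras are not spinorial. Neither is any Lie algebra without a Levi factor $\so(n,1)$.

\begin{maintheorem}\label{T:B}
Let $f$ and $f'$ be affine diffeomorphisms of finite-volume homogeneous spaces $(X=G/B,\mu)$ and $(X'=G'/B',\mu')$, with $f$ ergodic. Let $h\colon X\to X'$ be a homeomorphism with $h\circ f=f'\circ h$. Then $h_*\mu=\mu'$. Moreover, either $h$ is a real analytic diffeomorphism, or both of the following hold:
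\begin{enumerate}
\item[(i)] for any Riemannian distances on $X$ and $X'$, and $\mu$-almost every $x$,
\[
\limsup_{x_1\to x}\frac{d(h(x_1),h(x))}{d(x_1,x)^{1/2}}>0;
\]
\item[(ii)] the Lie algebras of $G$ and $G'$ are spinorial.
\end{enumerate}
\end{maintheorem}

\begin{corollary}\label{C:main}
Let $f$ be an ergodic affine diffeomorphism of a finite-volume homogeneous space $G/B$.
\begin{enumerate}
\item An element of $\cZ^0(f)$ lies in $\cZ^\omega(f)$ if it is locally H\"older with exponent greater than $1/2$, or if it is differentiable on a set of positive measure.
\item If $\fg$ is not spinorial, then $\cZ^0(f)=\cZ^\omega(f)$.
\item If $f$ is weakly mixing and $G$ acts effectively, then every element of $\cZ^\omega(f)$ is affine.
\end{enumerate}
\end{corollary}

Part (1) lowers the regularity required in \cite{DWWX25}. Parts (2) and (3) extend Walters's theorem \cite{Wa70} from nilpotent groups to all non-spinorial groups. The next result shows that the exponent in (1) is optimal and that the hypothesis in (2) cannot be dropped.

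\begin{maintheorem}\label{T:C}
There is a weakly mixing translation $f$ of a compact $7$-dimensional homogeneous space such that $\cZ^0(f)$ contains a subgroup isomorphic to $\ZZ^8$ which consists of $1/2$-H\"older homeomorphisms and meets $\cZ^1(f)$ trivially.
\end{maintheorem}

\begin{remark}
We do not claim that every spinorial group gives rise to non-smooth symmetries. We also do not treat the bi-homogeneous spaces and the other applications considered in \cite{DWWX26}.
\end{remark}

\subsection{Organization of paper and strategy of proof}

In Section \ref{S:split}, we remove the elliptic part of an ergodic affine map by passing to a compact abelian extension. The result is an ergodic affine map of a quotient by a \emph{lattice}, and its linear part has positive eigenvalues. Over such a map, every equivariant function with values in a linear representation with positive eigenvalues is constant. This takes the place of compactness.

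In Section \ref{S:A}, we prove Theorem \ref{T:A}. The non-ergodic case adapts the constructions of \cite{DWWX26}. In the ergodic case we study the displacement of a symmetry rather than its derivative.

Section \ref{S:cocycle} is the core of the paper. A conjugacy defines a continuous cocycle, which is constant exactly when the conjugacy is affine. We first prove constancy along the radical and along the centralizer of a maximal split torus. We then show that the smallest analytic submanifold containing a germ of the graph of the cocycle is a local group. Constancy can fail only if this group is larger than $G$. The weights of $\mathfrak{sl}_2$ then force the cocycle to scale exactly like $t^{1/2}$ along some root direction.

In Section \ref{S:B}, we deduce Theorem \ref{T:B} and Corollary \ref{C:main}. In Section \ref{S:C}, we prove Theorem \ref{T:C}.

\section{Reduction to split affine maps}\label{S:split}

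From now on we replace $G$ by its universal cover, and we identify automorphisms of $G$ with automorphisms of $\fg$. A diffeomorphism $f$ of $X$ is affine exactly when
\[
f(gx)=\alpha(g)f(x)\qquad(g\in G,\ x\in X)
\]
for some $\alpha\in\Aut(G)$. We call $\alpha$ the \textsl{linear part} of $f$. By uniqueness of the invariant probability measure, $f$ preserves $\mu$.

\subsection{Three lemmas on split maps}

A real linear map is \textsl{split} if all its eigenvalues are real and positive. Every $A\in\GL(V)$ has a Jordan decomposition $A=A_eA_s=A_sA_e$, where $A_s$ is split and $A_e$ generates a relatively compact group. Both factors lie in every algebraic group containing $A$. A split automorphism of a Lie algebra has the form $\beta=e^D$, where $D$ is a derivation with real eigenvalues.

The first lemma is the recurrence argument familiar from the proofs of Borel's density theorem in \cite{Fur,Dani80}.

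\begin{lemma}\label{L:rec}
Let $F$ be a measure-preserving transformation of a probability space $Y$, let $A\in\GL(V)$, and let $u$ be a measurable map on $Y$ with $u\circ F=Au$.
\begin{enumerate}
\item If $u$ takes values in $V$, then $A_su=u$ almost everywhere.
\item If $A$ is split and $u$ takes values in $V$ or in a Grassmannian of $V$, then $u\circ F=u$ almost everywhere. If $F$ is also ergodic, then $u$ is almost everywhere constant.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\ne0$, the Jordan form gives $\lambda>0$ and $d\ge0$ such that $\lambda^{-n}n^{-d}A_s^nv$ converges to a $\lambda$-eigenvector of $A_s$. Hence every nonzero limit point of $(A_s^nv)_{n\ge0}$ is fixed by $A_s$, and every $A_s$-recurrent line is fixed by $A_s$.

By Poincar\'e recurrence, almost every value of $u$ is $A$-recurrent. Suppose that $A^{n_j}v\to v$ with $n_j\to\infty$. We may assume that $A_e^{n_j}\to k$. Then $A_s$ fixes $k^{-1}v$, and so it fixes $v$. This proves (1). Part (2) follows, using the Pl\"ucker embedding for Grassmannians.
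\end{proof}

All our measures have full support. For continuous $u$, the conclusions therefore hold everywhere.

\begin{lemma}\label{L:ado}
Let $\beta$ be a split automorphism of a simply connected Lie group $L$. There are a representation $\iota\colon L\to\GL(W)$ with discrete kernel and a split $T\in\GL(W)$ such that $\iota(\beta(g))=T\iota(g)T^{-1}$ for all $g\in L$.
\end{lemma}

\begin{proof}
Write $\beta=e^D$. Ado's theorem gives a faithful representation $\iota$ of $\fl\rtimes\RR D$. Conjugation by $T_0=e^{\iota(D)}$ preserves $\iota(\fl)$ and acts on it as $\beta$. Since $\beta$ is split, the same is true of $T=(T_0)_s$.
\end{proof}

For a split automorphism $\beta=e^D$ of $G$, let $J_\beta$ be the connected normal subgroup whose Lie algebra is the ideal generated by $D\fg$. It is closed because $G$ is simply connected, and $\beta$ acts trivially on $G/J_\beta$. The next lemma is proved by suspension, as in \cite{Dani77,DWWX26}.

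\begin{lemma}\label{L:mautner}
Let $F$ be an affine map of a finite-volume homogeneous space $X=G/B$ with split linear part $\beta$. Then every $F$-invariant function in $L^2(X)$ is $J_\beta$-invariant.
\end{lemma}

\begin{proof}
We use Moore's theorem \cite[Theorem 1.1]{Moore}. Given an element $w$ of the Lie algebra of a connected Lie group, let $\mathfrak j$ be the smallest ideal modulo which $\Ad(\exp\RR w)$ is relatively compact. The theorem says that, in any unitary representation, a vector fixed by $\exp\RR w$ is fixed by $\exp\mathfrak j$. For $w=D\in\fg\rtimes\RR D$, the ideal $\mathfrak j$ is the Lie algebra of $J_\beta$, because $D$ has real eigenvalues.

Consider the quotient of $X\times\RR$ by $(x,t+1)\sim(Fx,t)$. The suspension flow and the action $g[x,t]=[\beta^{-t}(g)x,t]$ combine to a measure-preserving action of $G\rtimes\RR$. An $F$-invariant function $\psi$ defines the flow-invariant function $[x,t]\mapsto\psi(x)$. This function is $J_\beta$-invariant by Moore's theorem, and hence so is $\psi$.
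\end{proof}

\subsection{Existence of a nonconstant invariant analytic function}\label{SS:ext}

Let $f$ be affine with linear part $\alpha=\alpha_e\beta$, where $\beta=\alpha_s$. An \textsl{elliptic hull} of $f$ consists of a torus $K$, an element $\kappa\in K$ generating a dense subgroup, and a continuous homomorphism $K\to\Aut(G)$ sending $\kappa$ to $\alpha_e$. Then $(K,\kappa^m)$ is an elliptic hull of $f^m$ for all $m\ge1$. Any two affine maps have a common power for which one pair $(K,\kappa)$ serves both: take for $K$ the identity component of the closed group generated by $(\alpha_e,\alpha'_e)$.

Suppose that $f$ has an elliptic hull. Put
\[
\wh X=X\times K,\qquad F(x,k)=(f(x),\kappa k).
\]
Let $K$ act by translation on the second factor, and let $G$ act by $g*(x,k)=(k(g)x,k)$. These actions generate a transitive measure-preserving action of a semidirect product $\wh G$ of $G$ with the universal cover of $K$. The map $F$ commutes with $K$. Since $\beta$ commutes with $K$, we have
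\[
F(g*(x,k))=\beta(g)*F(x,k).
\]
So $F$ is affine, and its linear part is the split automorphism of $\wh G$ that extends $\beta$ by the identity on $\fk$. We still denote it by $\beta$. Write $\wh X=\wh G/\wh B$.

\begin{lemma}\label{L:decomp}
There is a closed $\beta$-invariant subgroup $C\supseteq\wh B$ such that the projection $p\colon\wh X\to\Omega:=\wh G/C$ satisfies $p\circ F=p$, and every $F$-invariant $L^2$ function factors through $p$.
\end{lemma}

\begin{proof}
Write $F(g\wh B)=\beta(g)n\wh B$. Let $C$ be the closed subgroup generated by $J_\beta$, $\wh B$ and $n$. Since $\beta(g)\in gJ_\beta$ for all $g$, we have $\beta(C)=C$ and $p\circ F=p$.

Regard an $F$-invariant $L^2$ function $\psi$ as an element of $L^1_{\rm loc}(\wh G)$. By Lemma \ref{L:mautner} it descends to $\wh G/J_\beta$. Hence $\psi(g)=\psi(\beta(g)n)=\psi(gn)$ almost everywhere. The right translations fixing $\psi$ form a closed group, and this group contains $J_\beta$, $\wh B$ and $n$.
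\end{proof}

If $K$ acts transitively on $\Omega$, then $f$ is ergodic. Indeed, an $f$-invariant function gives a $K$-invariant function on $\Omega$. Suppose instead that $K$ has two orbits on $\Omega$. By the embedding theorem for analytic manifolds \cite{Gra} and polynomial approximation, some analytic function on $\Omega$ is positive on one orbit and negative on the other. Average it over $K$ and compose with $p$. This gives a nonconstant $f$-invariant analytic function on $X$.

The following consequence should be compared with the smooth statement \cite[Proposition 2.3]{DWWX26} and the analytic statement for flows \cite[Remark 2.2]{DWWX26}.

\begin{corollary}\label{C:analytic}
Let $f$ be affine. If some power $f^q$, $q\ge1$, is not ergodic, then $f$ has a nonconstant invariant analytic function. In particular, all positive powers of an ergodic affine map are ergodic.
\end{corollary}

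\begin{proof}
Choose a multiple $m$ of $q$ such that $f^m$ has an elliptic hull. Since $f^m$ is not ergodic, it has a nonconstant invariant analytic function $\psi$. The elementary symmetric functions of $\psi,\psi\circ f,\dots,\psi\circ f^{m-1}$ are $f$-invariant. If they were all constant, $\psi$ would take finitely many values on the connected space $X$.
\end{proof}

\subsection{The split model of an ergodic affine map}

A \textsl{split model} is an ergodic affine map, with split linear part, of a space $L/\Gamma$, where $L$ is connected and simply connected and $\Gamma$ is a lattice.

\begin{proposition}\label{P:model}
Let $f$ be ergodic with elliptic hull $(K,\kappa)$. There is a closed connected analytic submanifold $Y\subseteq\wh X$ such that the following hold, once $(f,\kappa)$ is replaced by $(f^m,\kappa^m)$ for any sufficiently divisible $m$.
\begin{enumerate}
\item Let $K_Y=\{k\in K:kY=Y\}$. The translates $kY$ are the fibers of an analytic, $K$-equivariant, $F$-invariant map $\wh X\to K/K_Y$. In particular, the projection $\pi\colon Y\to X$ is an analytic principal $K_Y$-bundle.
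\item $Y=L/\Gamma$ and $F|_Y$ is a split model. The Haar measure of $Y$ projects to $\mu$.
\item If $\fl$ is spinorial, then so is $\fg$.
\end{enumerate}
\end{proposition}

\begin{proof}
We divide the proof into three steps.

\step{Step 1: The ergodic components.}
Since $f$ is ergodic, $K$ acts transitively on $\Omega$. The fiber $C/\wh B$ of $p$ carries a $C$-invariant probability measure $\nu$ \cite[Lemma 1.6]{Rag}. The $K$-translates of $\nu$ are the conditional measures of $\mu\times dk$ on the fibers of $p$.

The measure $\nu$ is ergodic for $F$. To see this, let $E\subseteq C/\wh B$ be an invariant Borel set, and translate it to all fibers by a Borel section $\Omega\to K$. The union is an invariant set with conditional measure $\nu(E)$ in every fiber. By Lemma \ref{L:decomp}, $\nu(E)\in\{0,1\}$.

The components of $C/\wh B$ have equal measure, so there are finitely many, and $F$ permutes them cyclically. Let $Y=C^0\wh B/\wh B$. Some power of $F$ preserves $Y$ and is ergodic on it. This power is affine for the action of $C^0$, so its own powers are ergodic by Corollary \ref{C:analytic}.

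The space $\wh G/C^0\wh B$ is a connected finite cover of $\Omega$. The orbits of $K$ on it are open, so it equals $K/K_Y$. This gives (1). The assertion about measures follows from the description of the conditional measures.

\step{Step 2: The stabilizers are discrete.}
For $y\in Y$, let $\mathfrak i_y\subseteq\fc$ be the isotropy algebra of $y$. Then $\mathfrak i_{Fy}=\beta\mathfrak i_y$, so $\mathfrak i_y=\mathfrak i$ is constant by Lemma \ref{L:rec}. Thus $\mathfrak i$ is a $\beta$-invariant ideal acting trivially on $Y$. The simply connected group $L$ with Lie algebra $\fl=\fc/\mathfrak i$ acts transitively on $Y$, with discrete stabilizers and a finite invariant measure. This gives (2).

\step{Step 3: Levi subalgebras.}
Let $\bar\fs$ be the quotient of $\wh\fg$ by its radical, and let $\bar\fc$ be the image of $\fc$ in $\bar\fs$. The adjoint orbit $O$ of $\bar\fc$ in the Grassmannian of $\bar\fs$ is an equivariant image of $\Omega$. So it has an invariant probability measure, and it is a quotient of the torus $K$.

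By Lemma \ref{L:rec}, split elements of the adjoint group act trivially on $O$. These elements generate the noncompact simple factors. Hence $O$ is an orbit of a compact connected semisimple group, and its fundamental group is finite. Being a torus, $O$ is a point. Thus $\bar\fc$ is an ideal.

Since $\wh\fg=\fc+\fk$, the semisimple algebra $\bar\fs/\bar\fc$ is abelian, and so it is zero. Therefore a Levi subalgebra of $\fc$ is a Levi subalgebra of $\wh\fg$, and hence of $\fg$. It acts trivially on $\wh\fg/\fg$, and $\fl$ is a subquotient of $\wh\fg$ as a module over it. This gives (3).
\end{proof}

\begin{lemma}\label{L:lift}
Let $f,f'$ be ergodic affine maps with a common elliptic hull, and let $Y,Y'$ satisfy the conclusions of Proposition \ref{P:model}. Let $h$ be a homeomorphism with $hf=f'h$. If $k\in K$ is such that $(h\times k)(Y)$ meets $Y'$, then $\wh h:=(h\times k)|_Y$ is a homeomorphism $Y\to Y'$ with $\wh hF=F'\wh h$ and $\pi'\wh h=h\pi$. Such a $k$ always exists.
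\end{lemma}

\begin{proof}
The composition of $h\times k$ with $\wh X'\to K/K_{Y'}$ is continuous and $F$-invariant, so it is constant on $Y$. The same argument applies to $(h\times k)^{-1}$ and $Y'$. Finally, $k$ exists because $KY'=\wh X'$.
\end{proof}

\section{Proof of Theorem \ref{T:A}}\label{S:A}

\subsection{The non-ergodic case}

The construction in this subsection follows \cite[Lemma 4.2 and Proposition 3.1]{DWWX26}. We replace boundedness by recurrence, and we keep track of completeness and analyticity.

Corollary \ref{C:analytic} gives a nonconstant $f$-invariant analytic function $\Psi$. After composing with $\arctan$, we may assume that $\Psi$ is bounded.

\step{Step 1: An invariant vector field.}
Define $j_x\colon\fg\to T_xX$ by $j_x(v)=\frac d{dt}\big|_{t=0}\exp(tv)x$, and put $\ell_x=d\Psi_x\circ j_x\in\fg^*$. Then $Df_x\circ j_x=j_{fx}\circ\alpha$ and $\ell_{fx}=\ell_x\circ\alpha^{-1}$. By Lemma \ref{L:rec}, $\ell_x\circ\beta=\ell_x$. So $\ell_x$ vanishes on all generalized eigenspaces of $\beta$ other than the one for the eigenvalue $1$, which we call $\fg_1$.

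Fix an $\alpha_e$-invariant inner product on $\fg_1$, and let $w(x)\in\fg_1$ be dual to $\ell_x|_{\fg_1}$. Then $w(fx)=\alpha_ew(x)$. The operator $D=\log\beta$ is nilpotent on $\fg_1$. The analytic vector fields
\[
\fX^{(i)}_x=\frac{j_x(D^iw(x))}{1+\|w(x)\|^2}\qquad(i\ge0)
\]
satisfy $f_*\fX^{(i)}=\sum_{l\ge0}\fX^{(i+l)}/l!$. Moreover $\fX^{(0)}\not\equiv0$, because $d\Psi(\fX^{(0)})=\|w\|^2/(1+\|w\|^2)$. Let $\fX$ be the last of these fields that is not identically zero. It is $f$-invariant.

For every smooth $\phi\colon\RR\to\RR$, the field $\phi(\Psi)\fX$ is $f$-invariant. It is also complete, since its integral curves have the form $g(t)x$ with $\dot g(t)g(t)^{-1}$ bounded. Let $h_\phi\in\cZ^\infty(f)$ be its time-one map.

\step{Step 2: Analytic families.}
Let $\phi$ range over the polynomials of degree less than $n$. Then $h_\phi\in\cZ^\omega(f)$. The derivative of $\phi\mapsto h_\phi(x)$ at $0$ is $\phi\mapsto\phi(\Psi(x))\fX_x$. Since $\fX\ne0$ on an open dense set, this expression vanishes for all $x$ only if $\phi=0$. So, for suitable points $x_1,\dots,x_l$, the map $\phi\mapsto(h_\phi(x_1),\dots,h_\phi(x_l))$ is an immersion at $0$. Thus a closed $n$-ball embeds in $\cZ^r(f)$, for every $n$ and every $r$. No $\cZ^r(f)$ can then be a finite-dimensional Lie group.

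\step{Step 3: The group of test functions.}
The set $\Psi(\{\fX\ne0\})$ contains an open interval. Choose nonzero smooth functions $\phi_n$, $n\ge1$, with pairwise disjoint compact supports in this interval and with $\|\phi_n\|_{C^n}\le2^{-n}$. Let $(t_n)$ be dense in $(0,1)$. The map
\[
C_c^\infty((0,1),\RR)\to\cZ^\infty(f),\qquad\rho\mapsto h_{\sum_n\rho(t_n)\phi_n},
\]
is continuous. The image of $\rho$ is the time-$\rho(t_n)$ map of $\phi_n(\Psi)\fX$ on the support of that field, and it is the identity away from these disjoint supports. So the map is a homomorphism.

A periodic flow preserves a Riemannian metric. Hence it is trivial if it fixes a nonempty open subset of the connected manifold $X$. Therefore the flow of $\phi_n(\Psi)\fX$ is not periodic. Any $\rho$ in the kernel thus vanishes at every $t_n$, and so $\rho=0$.\qed

\subsection{The ergodic case}

The group $\cZ^r(f)$ is closed in $\cZ^r(f^m)$, and closed subgroups of Lie groups are Lie groups. So we may replace $f$ by a power and use the split model $F$ on $Y=L/\Gamma$ from Proposition \ref{P:model}. Put
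\[
E=\{u\in L:\beta(u)=u,\text{ and $u$ commutes with $K_Y$ on }Y\}.
\]
This is a closed subgroup of $L$. It acts analytically on $X=Y/K_Y$ and commutes with $f$. We claim that \emph{if $h_j\to\id$ in $\cZ^0(f)$, then for large $j$ the map $h_j$ is induced by some $u_j\in E$, with $u_j\to e$.}

The map $K\times Y\to\wh X$ is open. By Lemma \ref{L:lift}, there are $k_j\to1$ such that $\wh h_j=(h_j\times k_j)|_Y$ is a homeomorphism of $Y$. These maps commute with $F$ and $K_Y$, and they converge to the identity on compact sets. Choose lifts $\tilde h_j\colon L\to L$ converging to the identity on compact sets, and a lift $\tilde F(g)=\beta(g)g_0$ of $F$.

We have $\tilde h_j(g\gamma)=\tilde h_j(g)\varphi_j(\gamma)$ for some automorphisms $\varphi_j$ of $\Gamma$. By discreteness, $\varphi_j(\gamma)=\gamma$ for each fixed $\gamma$ and all large $j$. Lattices in connected Lie groups are finitely generated (see \cite{GS}), so $\varphi_j=\id$ for large $j$. Similarly, $\tilde h_j\tilde F$ and $\tilde F\tilde h_j$ lift the same map and are close at $e$, so they are equal for large $j$. Hence the displacement
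\[
u_j\colon Y\to L,\qquad u_j(g\Gamma)=\tilde h_j(g)g^{-1},
\]
is well defined and continuous, and it satisfies $u_j\circ F=\beta(u_j)$.

Let $\iota$ be as in Lemma \ref{L:ado}. By Lemma \ref{L:rec}, $\iota\circ u_j$ is constant. Since $Y$ is connected and $\ker\iota$ is discrete, $u_j$ is constant. Its value lies in $E$ and tends to $e$. This proves the claim.

The homomorphism $E\to\cZ^r(f)$ is continuous, and by the claim it is open, for every $r$. Its image is the required Lie group. An element of $\cZ^0(f)$ that fixes a point with dense $f$-orbit is the identity. So this Lie group has a free orbit in $X$, and its dimension is at most $\dim X$, as in \cite[Proposition 6]{DWWX25}.\qed

\section{Continuous cocycles over a split model}\label{S:cocycle}

In this section, $F$ is a split model on $Y=L/\Gamma$, with linear part $\beta=e^D$ and base point $y_0=e\Gamma$. We fix a split $T\in\GL(W)$ and a continuous map $c\colon L\times Y\to\GL(W)$ with
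\begin{equation}\label{E:cocycle}
c(g_1g_2,y)=c(g_1,g_2y)\,c(g_2,y),\qquad c(\beta(g),Fy)=T\,c(g,y)\,T^{-1}.
\end{equation}
Our aim is to understand when $c(g,y)$ can depend on $y$.

The group $H=L\rtimes_\beta\ZZ$ acts on $Y$, with the generator of $\ZZ$ acting as $F$. We denote this generator by $F$ as well. Setting $c(F,y)=T$ extends $c$ to a cocycle on $H\times Y$. Let
\[
M=\{g\in H:c(g,y)\text{ does not depend on }y\},\qquad\tau(g)=c(g,y)\quad(g\in M).
\]
Then $M$ is a closed subgroup containing $F$, and $\tau$ is a continuous homomorphism. We write $\fm$ for the Lie algebra of $M$, and we also write $\tau$ for its derivative. Note that
\begin{equation}\label{E:equiv}
c(mgm^{-1},my)=\tau(m)\,c(g,y)\,\tau(m)^{-1}\qquad(m\in M).
\end{equation}

Fix a Levi decomposition $L=R\rtimes S$, and let $N$ be the nilradical of $L$. An element of $\fs$ is \textsl{hyperbolic} if its adjoint action is diagonalizable over $\RR$.

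\subsection{Three criteria for constancy}

Criteria (2) and (3) below are in the spirit of the centralizer and normalizer arguments in \cite{Rat,Wit87}.

\begin{lemma}\label{L:criteria}
\mbox{}
\begin{enumerate}
\item If $v\in\fl$ and $t\mapsto c(\exp tv,y)$ is a homomorphism for every $y$, then $v\in\fm$.
\item If $(g_t)$ is a continuous path in $L$ with $g_0=e$ and $g_t\beta(g_t)^{-1}\in M$ for all $t$, then $g_t\in M$ for all $t$.
\item Let $w\in\fs\cap\fm$ be hyperbolic. If $v$ commutes with $w$ and lies in the ideal of $\fs$ generated by $w$, then $v\in\fm$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mathfrak d$ be the set of $v\in\fl$ for which $\omega_y(v)=\frac d{dt}\big|_{t=0}c(\exp tv,y)$ exists and is continuous in $y$. Equivalently, the continuous function $g\mapsto c(g,y_0)$ has a continuous distributional derivative along the right-invariant field $v$. Hence $\mathfrak d$ is a subspace and $\omega_y$ is linear on it.

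By \eqref{E:cocycle}, $\mathfrak d$ is $\beta$-invariant and $\omega_{Fy}(\beta v)=T\omega_y(v)T^{-1}$. Lemma \ref{L:rec}, applied in $\Hom(\mathfrak d,\End W)$, shows that $\omega_y$ does not depend on $y$. A vector $v$ as in (1) lies in $\mathfrak d$ and satisfies $c(\exp tv,y)=e^{t\omega_y(v)}$. So $v\in\fm$.

(2) We have $g_tFg_t^{-1}=g_t\beta(g_t)^{-1}F\in M$. Put $A_t=\tau(g_tFg_t^{-1})$ and $u(y)=c(g_t,y)$. Evaluating $c$ on $g_tF$ in two ways gives
\begin{equation}\label{E:At}
u(Fy)\,T=A_t\,u(y).
\end{equation}
Let $\ell$ be a complex left eigenvector of $A_t$ with eigenvalue $\lambda$. Let $(w_i)$ be a basis in which $T$ is upper triangular, with diagonal entries $\lambda_i$. Since $u(y)$ is invertible, there is a first index $i$ for which $\psi(y)=\ell\,u(y)w_i$ is not identically zero. Then $\psi\circ F=(\lambda/\lambda_i)\psi$. By Lemma \ref{L:rec} and ergodicity, $|\psi|$ is constant. So $\lambda/\lambda_i$ is an eigenvalue of $F$ on $L^2(Y)$.

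There are only countably many such eigenvalues. Hence the characteristic polynomial of $A_t$ takes countably many values. It is continuous in $t$, so it equals that of $A_0=T$. Thus $A_t$ is split, and so is the operator $U\mapsto A_tUT^{-1}$ on $\End W$. By \eqref{E:At} and Lemma \ref{L:rec}, $u$ is constant.

(3) Fix $t$ and put $u(y)=c(\exp tv,y)$. By \eqref{E:equiv}, $u(\exp(w)y)=Au(y)$, where $A$ is conjugation by $\tau(\exp w)$. By Lemma \ref{L:rec} we may replace $A$ by $A_e$. So each coordinate $\psi$ of $u$ in a complex eigenbasis of $A_e$ satisfies $\psi(\exp(w)y)=\zeta\psi(y)$ with $|\zeta|=1$.

The bounded function $\psi_1=\psi/(1+|\psi|)$ satisfies the same equation. For $g\in S$ and $n\in\ZZ$, it follows that
\[
\|\psi_1\circ g-\psi_1\|_2=\|\psi_1\circ(\exp(nw)g\exp(-nw))-\psi_1\|_2.
\]
So $\psi_1$ is invariant under every element of $S$ contracted by $\exp(w)$ or by $\exp(-w)$. These elements generate the connected subgroup whose Lie algebra is the ideal generated by $w$. Hence $u$ is invariant under $\exp(\RR v)$. The cocycle identity now shows that (1) applies.
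\end{proof}

\subsection{Constancy along the radical}

\begin{lemma}\label{L:radical}
The radical $R$ is contained in $M$. Moreover, $R\Gamma$ is closed and the $R$-orbits in $Y$ are compact.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the stabilizer of $y_0$ in $H$, so that $\Lambda\cap L=\Gamma$. Let $\rho=c(\cdot,y_0)|_\Lambda$, which is a representation of $\Lambda$. We shall use the following fact:
\begin{equation}\label{E:density}
\text{a subspace $\mathfrak u\subseteq\fl$ normalized by $\Lambda$ is normalized by $H$.}
\end{equation}
It follows by applying Lemma \ref{L:rec} to the map $gy_0\mapsto\Ad(g)\mathfrak u$, $g\in H$.

\step{Step 1: Lattices in $R$ and $N$.}
By Auslander's theorem \cite[Theorem 8.24]{Rag}, the identity component of $\overline{R\Gamma}$ is solvable. It is normalized by $\Lambda$, so it is normal by \eqref{E:density}, and it equals $R$. Thus $R\Gamma$ is closed, and $\Gamma\cap R$ is a lattice in $R$ \cite[Theorem 1.13]{Rag}. By Mostow's theorems \cite[Theorem 3.1 and Corollary 3.5]{Rag}, this lattice is cocompact, and $\Gamma_N=\Gamma\cap N$ is a cocompact lattice in $N$.

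\step{Step 2: The unipotent part of $\Gamma_N$.}
Let $P$ and $Q$ be the Zariski closures of $\rho(\Lambda)$ and $\rho(\Gamma_N)$. Then $Q$ is a solvable normal subgroup of $P$. Its unipotent elements form a subgroup, which contains $[P^0,Q^0]$. So
\[
\Gamma_1=\{\gamma\in\Gamma_N:\rho(\gamma)\text{ is unipotent}\}
\]
is a normal subgroup of $\Lambda$. Moreover $[\Lambda',\Gamma_N']\subseteq\Gamma_1$ for suitable finite-index subgroups $\Lambda'\le\Lambda$ and $\Gamma'_N\le\Gamma_N$.

Let $N_1$ be the smallest connected subgroup of $N$ containing $\Gamma_1$. Then $\Gamma_1$ is a cocompact lattice in $N_1$, and $N_1$ is normal in $H$ by \eqref{E:density}. The group $\Lambda'$ fixes a cocompact subgroup of $N/N_1$ pointwise, so it acts trivially on $\fn/\fn_1$. For $v\in\fn/\fn_1$, apply Lemma \ref{L:rec} to the map $g\Lambda'\mapsto\Ad(g)v$ on the finite-volume space $H/\Lambda'$. This shows that \emph{$\beta$ acts trivially on $N/N_1$}.

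\step{Step 3: A constant model along $N_1$.}
For $y=gy_0$, put $\Delta_y=g\Gamma_1g^{-1}$. The restriction of $c(\cdot,y)$ to $\Delta_y$ is a unipotent representation. By Malcev's theorem \cite[Theorem 2.11]{Rag}, it extends uniquely to a unipotent representation $\eta_y$ of $N_1$. Uniqueness gives
\[
\eta_{gy}(gng^{-1})=c(g,y)\,\eta_y(n)\,c(g,y)^{-1}\qquad(g\in H).
\]
So $\eta_y$ is continuous in $y$. Take $g=F$ and apply Lemma \ref{L:rec} in $\Hom(\fn_1,\End W)$. We find that $\eta_y=\eta$ is constant, and that $\eta(\beta(n))=T\eta(n)T^{-1}$.

The set of pairs
\[
Y_1=\{(n\Delta_y,y):n\in N_1,\ y\in Y\}=(N_1\rtimes L)/(\Gamma_1\rtimes\Gamma)
\]
is a finite-volume homogeneous space. The map $F_1(n\Delta_y,y)=(\beta(n)\Delta_{Fy},Fy)$ is affine, with split linear part $\beta\times\beta$. The function
\[
u(n\Delta_y,y)=c(n,y)\,\eta(n)^{-1}
\]
is well defined and continuous on $Y_1$, and $u\circ F_1=TuT^{-1}$. By Lemma \ref{L:rec}, $u$ is $F_1$-invariant.

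Let $N_2\subseteq N_1$ be the connected normal subgroup of $L$ whose Lie algebra is the ideal generated by $D\fn_1$. Lemma \ref{L:mautner}, applied to bounded continuous functions of $u$, shows that $u$ is invariant under $N_2\times\{e\}$. Since $u(\Delta_y,y)=I$, we get $c(n,y)=\eta(n)$ for all $n\in N_2$. Thus $N_2\subseteq M$.

\step{Step 4: From $N_2$ to $R$.}
Consider the chain $N_2\subseteq N_1\subseteq N\subseteq R$. The automorphism $\beta$ acts trivially on $N_1/N_2$ by the definition of $N_2$, and on $N/N_1$ by Step 2. It acts trivially on $R/N$ because derivations map $\fr$ into $\fn$. Three applications of Lemma \ref{L:criteria}(2) give $R\subseteq M$.
\end{proof}

\subsection{Constancy along the centralizer of a split torus}

\begin{lemma}\label{L:torus}
There is a maximal abelian subalgebra $\fa\subseteq\fs$ of hyperbolic elements such that $\fs^0:=\fz_\fs(\fa)$ is contained in $\fm$.
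\end{lemma}

\begin{proof}
The derivation induced by $D$ on $\fl/\fr\cong\fs$ is $\ad(a)$ for some $a\in\fs$. It has real eigenvalues, so $a=a_h+a_n$ with $a_h$ hyperbolic, $a_n$ nilpotent and $[a_h,a_n]=0$. For $g\in S$,
\[
g\beta(g)^{-1}\equiv g\exp(a)g^{-1}\exp(-a)\pmod R.
\]
By Lemmas \ref{L:radical} and \ref{L:criteria}(2), $\fz_\fs(a)\subseteq\fm$. In particular $a_h,a_n\in\fm$.

Apply the Jacobson--Morozov theorem in $\fz_\fs(a_h)$. It gives a hyperbolic element $w\in[a_n,\fs]$ with $[w,a_h]=0$ and $[w,a_n]=2a_n$; we take $w=0$ if $a_n=0$. For $g=\exp(tw)$ we have
\[
g\beta(g)^{-1}\equiv\exp((e^{2t}-1)a_n)\pmod R.
\]
So $w\in\fm$, again by Lemma \ref{L:criteria}(2).

The element $b_0=a_h+w\in\fm$ is hyperbolic. Since $[b_0,a_n]=2a_n$, it generates the same ideal $\fs'$ of $\fs$ as $a$ does. The complementary ideal lies in $\fz_\fs(a)\subseteq\fm$, and $\fz_{\fs'}(b_0)\subseteq\fm$ by Lemma \ref{L:criteria}(3). Thus $\fz_\fs(b_0)\subseteq\fm$, and any maximal $\fa$ containing $b_0$ will do.
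\end{proof}

\subsection{The analytic hull of the cocycle}

The next lemma is a local analytic version of the algebraic hull of a cocycle. Compare the topological approach of Feres--Labourie \cite{FL} and Gromov's open-dense arguments \cite{Gro}. Write
\[
\wh c(g,y)=(g,c(g,y))\in L\times\GL(W),\qquad\cC_y=\{\wh c(g,y):g\in L\},
\]
and let $\mathbf 1$ be the identity of $L\times\GL(W)$.

\begin{lemma}\label{L:hull}
There are a subalgebra $\fp\subseteq\fl\oplus\gl(W)$ and an open set $Y_0\subseteq Y$ of full measure such that, for every $y\in Y_0$:
\begin{enumerate}
\item $\log z\in\fp$ for all $z\in\cC_y$ close enough to $\mathbf 1$;
\item if an analytic submanifold contains a neighborhood of $\mathbf 1$ in $\cC_y$, then its tangent space at $\mathbf 1$ contains $\fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the germs at $\mathbf 1$ of analytic functions that vanish on $\cC_y$. Let $\fp_y$ be the common kernel of their differentials at $\mathbf 1$. Then (2) holds for $\fp_y$. Choose finitely many of these functions whose differentials form a basis of the annihilator of $\fp_y$. They cut out an analytic submanifold $\Sigma$ that contains $\cC_y$ near $\mathbf 1$ and has $T_{\mathbf 1}\Sigma=\fp_y$.

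If $z=\wh c(g,y)$, then $\cC_{gy}=\cC_yz^{-1}$. Hence
\begin{equation}\label{E:usc}
\fp_{gy}\subseteq(T_z\Sigma)z^{-1}\qquad\text{for $g$ near }e.
\end{equation}
So the set $Y_0$ on which $\dim\fp_y$ is minimal is open. For $y\in Y_0$ equality holds in \eqref{E:usc}, and therefore $\fp_y$ is continuous on $Y_0$.

By \eqref{E:cocycle}, $\fp_{Fy}=(\beta\oplus\Ad T)\fp_y$. So $Y_0$ is $F$-invariant, and it has full measure. By Lemma \ref{L:rec}, $\fp_y$ equals a fixed subspace $\fp$ on $Y_0$.

Now fix $y\in Y_0$. Let $\psi$ be an analytic function on $\Sigma$ that vanishes on $\cC_y$ near $\mathbf 1$. By equality in \eqref{E:usc}, $d\psi$ vanishes on $T_z\Sigma$ for all $z\in\cC_y$ near $\mathbf 1$. Thus the first partial derivatives of $\psi$, in analytic coordinates on $\Sigma$, also vanish on $\cC_y$ near $\mathbf 1$. By induction all derivatives do. Hence $\psi=0$ near $\mathbf 1$.

Let $\vartheta$ be a right-invariant $1$-form annihilating $\fp$. By equality in \eqref{E:usc}, the coefficients of $\vartheta|_\Sigma$ vanish on $\cC_y$ near $\mathbf 1$. So they vanish identically near $\mathbf 1$. Therefore all right-invariant fields defined by $\fp$ are tangent to $\Sigma$. Since $T_{\mathbf 1}\Sigma=\fp$, it follows that $\fp$ is a subalgebra and that $\Sigma$ coincides with the local group $\exp\fp$ near $\mathbf 1$. This proves (1).
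\end{proof}

\subsection{A key proposition}

Put $\fq=\fp\cap\gl(W)$. This is an ideal of $\fp$.

\begin{proposition}\label{P:key}
The ideal $\fq$ is nilpotent, and the projection $\fp\to\fl$ is onto. There is a representation $\sigma\colon\fs\to\gl(W)$ whose graph lies in $\fp$. If $c(g,y)$ depends on $y$ for some $g\in L$, then:
\begin{enumerate}
\item for some $v\in\fl$, the estimate $\|c(\exp tv,y)-I\|=o(t^{1/2})$ as $t\to0^+$ fails on a set of $y$ of positive measure;
\item $\fs$ has an ideal isomorphic to $\so(n,1)$, with positive restricted root $\chi$, whose action on $\fq$ through $\ad\circ\,\sigma$ has the weight $\chi/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\wh\tau(m)=(m,\tau(m))$, for $m$ in $M\cap L$ or in $\fm$. By Lemma \ref{L:hull}(1), $\wh\tau(\fm)\subseteq\fp$.

Fix a regular element $b\in\fa$, and put $\wh b=\wh\tau(b)$. Write $\fs=\fs^-\oplus\fs^0\oplus\fs^+$ according to the sign of the eigenvalues of $\ad b$. Let $S^-,S^0,S^+$ be the corresponding connected subgroups. Let $\gl^+$ (respectively $\gl^-$) be the sum of the generalized eigenspaces of $\ad\tau(b)$ on $\gl(W)$ for the eigenvalues with positive (respectively negative) real part. These are nilpotent associative algebras. Set
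\[
\fp^\pm=\fp\cap(\fs^\pm\oplus\gl^\pm),\qquad\fq^\pm=\fq\cap\gl^\pm.
\]

\step{Step 1: Stable and unstable directions.}
We claim that
\begin{equation}\label{E:horo}
\wh c(g,y)\in\exp\fp^\pm\qquad\text{for all }g\in S^\pm,\ y\in Y.
\end{equation}
We treat the sign $+$. The set $\exp\fp^+$ is closed, so by Poincar\'e recurrence we may assume that $y\in Y_0$ and that $y_j=\exp(-n_jb)y\to y$ for some $n_j\to\infty$. Put $g_j=\exp(-n_jb)g\exp(n_jb)$, so that $g_j\to e$. By \eqref{E:equiv},
\[
z_j:=\exp(-n_j\wh b)\,\wh c(g,y)\exp(n_j\wh b)=\wh c(g_j,y_j)\longrightarrow\mathbf 1.
\]
This forces $c(g,y)-I\in\gl^+$. Hence $\wh c(g,y)=\exp\zeta$ with $\zeta\in\fs^+\oplus\gl^+$.

Write $y_j=g_j'y$ with $g'_j\to e$. Then $z_j=\wh c(g_jg_j',y)\,\wh c(g_j',y)^{-1}$. By Lemma \ref{L:hull}(1), $\log z_j=e^{-n_j\ad\wh b}\zeta$ lies in $\fp$ for large $j$. Since $\wh b\in\fp$, we get $\zeta\in\fp$. This proves \eqref{E:horo}.

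In particular $\fp^\pm$ projects onto $\fs^\pm$. As $\fr+\fs^0\subseteq\fm$, the projection $\fp\to\fl$ is onto.

\step{Step 2: A bound on $\fq$.}
Let $\fe\subseteq\fp^+$ be any subalgebra such that $\wh c(g,y)\in\exp\fe$ for all $g\in S^+$ and $y\in Y$. We claim that
\begin{equation}\label{E:bound}
\fq\subseteq\fq^-\oplus(\fe\cap\fq).
\end{equation}
Every $g$ near $e$ is a product $rs_-s_0s_+$ of small elements of $R$, $S^-$, $S^0$ and $S^+$. By Lemmas \ref{L:radical} and \ref{L:torus} and by \eqref{E:horo}, near $\mathbf 1$ the set $\cC_y$ is contained in the local product
\[
\wh\tau(R)\cdot\exp\fp^-\cdot\wh\tau(S^0)\cdot\exp\fe.
\]
The four Lie algebras are linearly independent, so this product is an analytic submanifold. By Lemma \ref{L:hull}(2),
\[
\fp\subseteq\wh\tau(\fr)\oplus\fp^-\oplus\wh\tau(\fs^0)\oplus\fe.
\]
Taking the kernel of the projection to $\fl=\fr\oplus\fs^-\oplus\fs^0\oplus\fs^+$ gives \eqref{E:bound}.

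\step{Step 3: The representation $\sigma$.}
With $\fe=\fp^+$, \eqref{E:bound} says that $\fq=\fq^-\oplus\fq^+$. So $\ad\wh b$ is an invertible derivation of $\fq$. By Jacobson's theorem \cite{Jac}, a real Lie algebra with an invertible derivation is nilpotent.

By Levi's theorem, $\fp\to\fl$ has a homomorphic section $\wh\sigma(w)=(w,\sigma(w))$ over $\fs$. We have $\wh\sigma(b)=\wh b+q$ with $q\in\fq$. Suppose that $q$ lies in the $i$-th term $\fq_i$ of the lower central series. Choose $q'\in\fq_i$ with $[\wh b,q']=q$. Then $e^{\ad q'}(\wh b+q)\in\wh b+\fq_{i+1}$. After composing $\wh\sigma$ with finitely many such automorphisms, we may assume that $\wh\sigma(b)=\wh b$.

For $w\in\fs^0$, the element $\wh\sigma(w)-\wh\tau(w)$ of $\fq$ commutes with $\wh b$, so it is zero. Thus $\sigma=\tau$ on $\fs^0$. The $\fs$-module $\fq$ is the sum of its $\fa$-weight spaces $\fq_\nu$, and $\nu(b)\ne0$ for every weight $\nu$. Also $\fp^\pm=\fq^\pm\oplus\wh\sigma(\fs^\pm)$.

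If $\fq=0$, then \eqref{E:horo} shows that $\fs^\pm\subseteq\fm$, so $c$ does not depend on $y$. From now on we assume that $\fq\ne0$.

\step{Step 4: The error along a root direction.}
Let $\chi$ be a restricted root with $\chi(b)>0$, and let $v\ne0$ be in its root space. Then $v$ belongs to an $\mathfrak{sl}_2$-triple whose neutral element is the coroot $w_\chi\in\fa$, with $\chi(w_\chi)=2$ (see \cite[Proposition 6.52]{Kna}). By \eqref{E:horo} we can write
\[
c(\exp tv,y)=e^{\xi(t,y)}e^{t\sigma(v)},\qquad\xi(t,y)=\sum_\nu\xi_\nu(t,y)\in\fq^+,
\]
with $\xi_\nu$ continuous and $\fq_\nu$-valued. By \eqref{E:equiv},
\begin{equation}\label{E:scaling}
\xi_\nu\big(e^{\chi(w)}t,\exp(w)y\big)=e^{\nu(w)}\xi_\nu(t,y)\qquad(w\in\fa).
\end{equation}

Suppose that $\xi_\nu\not\equiv0$. Applying Lemma \ref{L:rec} to \eqref{E:scaling} with $w\in\ker\chi$ shows that $\nu$ vanishes on $\ker\chi$. So $\nu=k\chi/2$, where $k=\nu(w_\chi)$ is a positive integer. By the representation theory of $\mathfrak{sl}_2$, all of
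\[
\tfrac k2\chi,\ \tfrac{k-2}2\chi,\ \dots,\ -\tfrac k2\chi
\]
are weights of $\fq$. Zero is not a weight. Hence \emph{$k$ is odd and $\chi/2$ is a weight of $\fq$}.

\step{Step 5: The weight $\chi/2$ must occur in the error.}
The trace of $\ad\sigma(b)$ on $\fq$ is zero, so it has a least positive eigenvalue $\lambda$. Let $\fq_{>\lambda}$ be the sum of the $\fq_\nu$ with $\nu(b)>\lambda$.

Suppose that $\xi_{\chi/2}\equiv0$ for every pair $(\chi,v)$ as in Step 4. Then each nonzero $\xi_\nu$ has $k\ge3$, so $\nu(b)\ge3\chi(b)/2\ge3\lambda$. Thus $\wh c(\exp tv,y)$ always lies in the group $\exp\fe$, where $\fe$ is the subalgebra $\fq_{>\lambda}\oplus\wh\sigma(\fs^+)$. The elements $\exp tv$ generate $S^+$, so the cocycle identity shows that $\fe$ satisfies the hypothesis of Step 2. Then \eqref{E:bound} says that $\lambda$ is not an eigenvalue, which is a contradiction.

We may therefore fix $(\chi,v)$ with $\xi_{\chi/2}\not\equiv0$. After replacing $v$ by $-v$ if necessary, $\xi_{\chi/2}(t,\cdot)\not\equiv0$ for some $t>0$.

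\step{Step 6: Conclusion.}
By \eqref{E:scaling} with $w\in\RR w_\chi$, the distribution of the function $t^{-1/2}\xi_{\chi/2}(t,\cdot)$ on $Y$ is the same for all $t>0$. It is not the point mass at $0$. So these functions do not tend to $0$ almost everywhere as $t\to0^+$. At any $y$ where $\|c(\exp tv,y)-I\|=o(t^{1/2})$, we have $\xi(t,y)=o(t^{1/2})$. This proves (1). It also shows that $v\notin\fm$.

Let $\fs_1$ be the simple ideal of $\fs$ containing $v$. If its real rank were at least $2$, we could choose $0\ne w\in\fa\cap\fs_1\cap\ker\chi$, and Lemma \ref{L:criteria}(3) would give $v\in\fm$. So $\fs_1$ has real rank one.

The weight $\chi/2$ is not a root, since otherwise the weight string through it would contain $0$. Also $2\chi$ is not a root, since $\chi/2$ would take the non-integral value $1/2$ on its coroot. So the restricted roots of $\fs_1$ are just $\pm\chi$. By the classification of simple Lie algebras of real rank one, $\fs_1\cong\so(n,1)$ for some $n\ge2$. This proves (2).
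\end{proof}

\section{Proof of Theorem \ref{T:B}}\label{S:B}

In this section we apply Proposition \ref{P:key} to the cocycle defined by a conjugacy.

\begin{proof}[Proof of Theorem \ref{T:B}]
The map $f'$ has a dense orbit, so it is ergodic by Corollary \ref{C:analytic}. After passing to a common power, Proposition \ref{P:model} and Lemma \ref{L:lift} give split models $F$ on $Y=L/\Gamma$ and $F'$ on $Y'=L'/\Gamma'$, and a conjugacy $\wh h\colon Y\to Y'$ covering $h$.

\step{Step 1: The cocycle of a conjugacy.}
Since $L$ is simply connected and $\Gamma'$ is discrete, there is a unique continuous map $\Theta\colon L\times Y\to L'$ with
\[
\wh h(gy)=\Theta(g,y)\,\wh h(y),\qquad\Theta(e,y)=e.
\]
By uniqueness, $\Theta$ is a cocycle and $\Theta(\beta(g),Fy)=\beta'(\Theta(g,y))$. Let $(\iota,T)$ be given by Lemma \ref{L:ado} for $(L',\beta')$. Then $c=\iota\circ\Theta$ satisfies \eqref{E:cocycle}. Since $Y$ is connected and $\ker\iota$ is discrete, $\Theta(g,\cdot)$ is constant whenever $c(g,\cdot)$ is.

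Identify $\fl'$ with its image in $\gl(W)$. Lemma \ref{L:hull}(2) gives $\fp\subseteq\fl\oplus\fl'$. Since $\wh h$ is open, Lemma \ref{L:hull}(1) shows that $\fp$ projects onto $\fl'$. As $\fq$ is nilpotent, the radical of $\fp$ is the preimage of $\fr$, and the graph of $\sigma$ is a Levi subalgebra of $\fp$. Consequently
\begin{equation}\label{E:levi}
\sigma(\fs)\text{ is a Levi subalgebra of }\fl',\qquad\tau(\fr)\subseteq\fr'.
\end{equation}

\step{Step 2: The dichotomy.}
Suppose that $c$ does not depend on $y$. Then $\wh h(gy)=\varphi(g)\wh h(y)$ for a continuous homomorphism $\varphi\colon L\to L'$. Since $\wh h$ is a homeomorphism, $\varphi$ is an isomorphism, and $\wh h$ is an analytic diffeomorphism. The bundles $\pi$ and $\pi'$ have local analytic sections, so $h$ is an analytic diffeomorphism too.

Suppose now that $c$ depends on $y$. The set of $x$ at which the $\limsup$ in (i) vanishes is Borel and $f$-invariant. So it is null or conull. At every $y$ lying over a point of this set, the map $\wh h=(h\times k)|_Y$ satisfies the same estimate, and hence $\|c(\exp tv,y)-I\|=o(t^{1/2})$ for all $v\in\fl$. By Proposition \ref{P:key}(1), the set is not conull. This proves (i). In particular, $h$ is not analytic.

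Since $\fq\subseteq\fl'$, Proposition \ref{P:key}(2) and \eqref{E:levi} show that $\fl'$ is spinorial. By Proposition \ref{P:model}(3), so is $\fg'$. The same argument applied to $h^{-1}$ shows that $\fg$ is spinorial. This proves (ii).

\step{Step 3: Preservation of the measure.}
Let $\nu$ and $\nu'$ be the Haar measures of $Y$ and $Y'$. By Lemma \ref{L:radical} and \eqref{E:levi}, we have $\wh h(ry)=\varphi(r)\wh h(y)$ for a homomorphism $\varphi\colon R\to R'$. The same holds for $\wh h^{-1}$, so $\varphi$ is an isomorphism. Hence $\wh h_*\nu$ is $R'$-invariant, and $\wh h$ descends to a conjugacy $L/R\Gamma\to L'/R'\Gamma'$.

These quotients are homogeneous under semisimple groups, which are not spinorial. By Step 2 the induced conjugacy is analytic. It sends Haar measure to an absolutely continuous invariant probability measure, which is Haar measure by ergodicity.

Thus $\wh h_*\nu$ and $\nu'$ are both $R'$-invariant and have the same projection to $L'/R'\Gamma'$. Each fiber is a compact $R'$-orbit and carries a unique invariant probability measure. So $\wh h_*\nu=\nu'$. Projecting to $X'$ gives $h_*\mu=\mu'$.
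\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
Parts (1) and (2) follow directly from Theorem \ref{T:B}.

If $f$ is weakly mixing, then the map $F$ of Section \ref{SS:ext} is ergodic on $X\times K$. So $Y=X\times K$, and $\fl$ is the algebra of vector fields induced by $\wh\fg$. Let $h\in\cZ^\omega(f)$. By Step 2 above, $h\times\id$ normalizes $\fl$. It also preserves each slice $X\times\{k\}$.

The fields in $\fl$ that are tangent to the slices are exactly those induced by $\fg$. On $X\times\{1\}$ they restrict to the fields of the original action of $G$. So $h$ normalizes the image of $G$ in $\mathrm{Diff}(X)$. For an effective action, this means that $h$ is affine.
\end{proof}

\section{An example where the exponent $1/2$ is attained}\label{S:C}

In this section we prove Theorem \ref{T:C}. The map $f$ is a time-$t$ map of one of Tomter's Anosov flows \cite{Tom}. Its symmetries are given by Weierstrass-type series, like the conjugacies in de la Llave's example \cite{Lla}.

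\begin{proof}[Proof of Theorem \ref{T:C}]
Let $\cO$ be an order in a quaternion division algebra over $\mathbb Q$ that splits over $\RR$. We view $\cO$ as a lattice in $V=M_2(\RR)$. Let $\Gamma_0$ be a torsion-free subgroup of finite index in the group of elements of $\cO$ of norm one. It is a cocompact lattice in $\SL_2(\RR)$, isomorphic to the fundamental group of a closed surface of genus at least $2$. Let $\SL_2(\RR)$ act on $V$ by left multiplication, and put
\[
G=V\rtimes\SL_2(\RR),\qquad X=G/(\cO\rtimes\Gamma_0),\qquad a=\begin{pmatrix}2&0\\0&1/2\end{pmatrix}.
\]
Then $X$ is compact of dimension $7$. Let $f$ be left translation by $a$. Its linear part $\beta=\Ad a$ is split, and $J_\beta$ is the whole group. The same holds for $f\times f$. By Lemma \ref{L:mautner}, $f\times f$ is ergodic, so $f$ is weakly mixing.

\step{Step 1: Symmetries from cohomology classes.}
The Euler characteristic of $\Gamma_0$ is at most $-2$, so $\dim H^1(\Gamma_0,V)\ge2\dim V=8$. Since $H^1(\Gamma_0,V)=H^1(\Gamma_0,\cO)\otimes\RR$, we can choose cocycles $z_1,\dots,z_8\colon\Gamma_0\to\cO$ that are linearly independent in $H^1(\Gamma_0,V)$.

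Let $z$ be one of them. A partition of unity gives a smooth map $s_0\colon\SL_2(\RR)\to V$ with
\begin{equation}\label{E:section}
s_0(g\gamma)=s_0(g)+g\,z(\gamma)\qquad(\gamma\in\Gamma_0).
\end{equation}
Then $\epsilon(g)=s_0(ag)-as_0(g)$ is a smooth function on the compact space $\SL_2(\RR)/\Gamma_0$. Write $\epsilon=\epsilon^++\epsilon^-$ according to the eigenvalues $2$ and $1/2$ of $a$ on $V$, and set
\[
s(g)=s_0(g)+\sum_{n\ge0}2^{-n-1}\epsilon^+(a^ng)-\sum_{n\ge1}2^{1-n}\epsilon^-(a^{-n}g).
\]
The map $s$ satisfies \eqref{E:section}, and telescoping gives $s(ag)=as(g)$.

Translation by $a^{\pm n}$ on $\SL_2(\RR)/\Gamma_0$ has Lipschitz constant $O(4^n)$. At two points at distance $\delta$, the values of each series therefore differ by at most
\[
O\Big(\sum_{n\ge0}2^{-n}\min\{1,4^n\delta\}\Big)=O(\delta^{1/2}).
\]
So $s$ is locally $1/2$-H\"older.

For $z=\sum n_iz_i$ with $n_i\in\ZZ$, let $s$ be the corresponding integer combination of the eight maps just constructed. By \eqref{E:section}, the formula
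\[
h_z(v,g)=(v+s(g),g)
\]
defines a map of $X$. It is $1/2$-H\"older, it commutes with $f$, and $h_{z+z'}=h_zh_{z'}$. We obtain a homomorphism $\ZZ^8\to\cZ^0(f)$.

\step{Step 2: Non-smoothness.}
Suppose that $h_z$ is $C^1$. Then so is $s$. For $w\in\mathfrak{sl}_2(\RR)$, put
\[
\omega_g(w)=\frac d{dt}\Big|_{t=0}\exp(-tw)\,s(\exp(tw)g).
\]
By \eqref{E:section}, $\omega$ is a continuous map $\SL_2(\RR)/\Gamma_0\to\Hom(\mathfrak{sl}_2(\RR),V)$. It satisfies $\omega_{ag}(\Ad_aw)=a\,\omega_g(w)$. The eigenvalues of $a$ on $\Hom(\mathfrak{sl}_2(\RR),V)$ are odd powers of $2$, so $\omega=0$ by Lemma \ref{L:rec}.

Hence $g^{-1}s(g)$ is a constant $v_0$. Then $z(\gamma)=s(\gamma)-s(e)=\gamma v_0-v_0$ is a coboundary, and all the $n_i$ vanish. So the homomorphism $\ZZ^8\to\cZ^0(f)$ is injective, and its image meets $\cZ^1(f)$ trivially.
\end{proof}

\end{document}
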